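\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathbf{E}}

\title{Almost polynomial length LDCs and almost optimal PIR}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A locally decodable code (LDC) allows any bit of the message to be recovered from a few coordinates of a corrupted codeword. We show that for every $\eps>0$ there are binary linear LDCs $\cC:\bits^k\to\bits^n$ with $O((\log\log k)^2)$ queries and length $n\le\exp(O((\log k)^{1+\eps}))$. With another factor of $O(\log\log\log k)$ in the number of queries, they tolerate a constant fraction of errors. Reed--Muller codes need $\Omega(\log k/\log\log k)$ queries to be this short. With as few queries as ours, the best previous length was $\exp((\log k)^{O(\log\log k)})$, due to Ball, Podolskii and Prior (2026).

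The same construction gives a one-round, perfectly private information retrieval (PIR) scheme for $k$ bits of data with total communication $(\log k)^{1+o(1)}$. It uses $(\log\log k)^{2+o(1)}$ servers, each of which answers with one bit. Every PIR scheme communicates at least $\log k$ bits, so the exponent is optimal. To our knowledge, the best published bound for any number of servers was $O(\log^2k\log\log k)$, due to Chor, Goldreich, Kushilevitz and Sudan (FOCS 1995).
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is about how short an error-correcting code can be if it has a local decoder. A code $\cC:\bits^k\to\Sigma^n$ is a \textsf{locally decodable code (LDC)} if a randomized algorithm, given $i\in[k]$ and a word close to $\cC(y)$, can recover $y_i$ after reading $q$ symbols of that word \cite{KT00}. It is a \textsf{locally correctable code (LCC)} if every symbol of the codeword can be recovered in this way. The central question for both notions is how the length $n$ depends on the \textsf{query complexity} $q$.

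LDCs are closely tied to \emph{information-theoretic private information retrieval (PIR)} \cite{CGKS98}. Here $q$ servers hold the same database $y\in\bits^k$, and a user wants to learn $y_i$ while no single server learns anything about $i$. If the queries are uniformly random $\ell$-bit strings, then the table of all possible answers is a $q$-query LDC of length $q2^\ell$. Communication in PIR therefore corresponds to the logarithm of the length of the code. Communication $O(\log k)$, the cost of retrieval with no privacy at all, corresponds to polynomial length.

Strong lower bounds are known only for very few queries. Binary $2$-query LDCs have exponential length \cite{KdW04}. Bhattacharyya, Gopi and Tal \cite{BGT17} proved that zero-error $2$-query LCCs satisfy $n\ge\exp(\Omega(k/\log|\Sigma|))$ over every alphabet. They were motivated by the lack of progress on lower bounds for PIR, and they noted that the scheme of Dvir and Gopi \cite{DG16} rules out such a bound for LDCs. For three or more queries, no superpolynomial lower bound is known for general LDCs.

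On the side of constructions, Reed--Muller codes have polynomial length with $(\log k)^{1+\eps}$ queries. They give a PIR scheme with $O(\log k)$ servers and total communication $O(\log^2k\log\log k)$ \cite{BF90,CGKS98}. With $q$ queries, however, their length is $\exp(\Omega(k^{1/q}))$. Matching vector codes \cite{Yek08,Efr12,DGY11,DG16} are much shorter when $q$ is small; see \cite{GR26} for recent work on them. Very recently, Ball, Podolskii and Prior \cite{BPP26} obtained $2$-server PIR with communication $(\log k)^{O(\log\log k)}$, and $3$-query LDCs of length $\exp((\log k)^{O(\log\log k)})$. They asked whether more servers or queries can improve these bounds. We know of no published LDC that has $(\log k)^{1-\Omega(1)}$ queries and even quasi-polynomial length.

We show that about $(\log\log k)^2$ queries suffice to bring $\log n$ almost all the way down to $\log k$.

\begin{theorem}[Informal]\label{thm:main}
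Fix $\eps>0$. For every $k$, the following objects exist.
\begin{enumerate}
\item A one-round PIR scheme for $k$ bits with perfect privacy and perfect correctness, $q=O((\log\log k)^2)$ servers, one-bit answers and total communication $O((\log k)^{1+\eps})$.
\item A binary linear LDC of length $n\le\exp(O((\log k)^{1+\eps}))$ with $q=O((\log\log k)^2)$ queries, whose decoder errs with probability at most $q\delta$ when a $\delta$ fraction of the codeword is corrupted.
\item A binary linear LDC of length $n\le\exp(O((\log k)^{1+\eps}))$ with $O(q\log q)$ queries, whose decoder errs with probability at most $1/3$ when a $1/20$ fraction of the codeword is corrupted.
\end{enumerate}
\end{theorem}

\subsection{Discussion of Main Result}

The full statement, Theorem~\ref{thm:formal}, has a free integer parameter $h\ge3$. It gives $q$ servers and $\ell$-bit queries with
\[
q\le 2^{O(h^2)}(\log\log k)^2,\qquad \ell\le 2^{O(h^2)}(\log\log k)^4(\log k)^{1+7/h}.
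\]
If $h$ tends to infinity slowly, we get $(\log\log k)^{2+o(1)}$ servers and total communication $(\log k)^{1+o(1)}$. We also get LDCs of length $k^{(\log k)^{o(1)}}$ with $(\log\log k)^{2+o(1)}$ queries that tolerate a constant fraction of errors. Taking $h\approx(\log\log k)^{1/3}$ gives total communication
\[
\log k\cdot 2^{O((\log\log k)^{2/3})}.
\]

The exponent of $\log k$ cannot be improved. For codes this is just $n\ge k$. For a one-round PIR scheme with $\ell$ query bits and $a$ answer bits in total, the table of all possible answers has at most $a2^\ell$ bits and determines the database. Hence $\ell+a\ge\log k$. So when the number of servers is unrestricted, the optimal communication of PIR is $(\log k)^{1+o(1)}$.

Our result also limits what a lower bound can say. No bound of the form $n\ge\exp((\log k)^{1+\Omega(1)})$ holds for LDCs with $(\log\log k)^{2+\Omega(1)}$ queries, even if the code is binary and linear and the decoder is zero-error in the sense of \cite{BGT17}.

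We do not obtain polynomial length, and we do not improve on \cite{BPP26} when the number of queries is constant. Our decoder recovers only message bits. We do not know whether LCCs with these parameters exist; if they do not, then the separation of \cite{BGT17} between decoding and correcting persists far beyond two queries.

\subsection{Proof Overview}\label{sec:overview}

We view the database as a function $f$ on $X=\F_b^d$, where $b$ is a large constant power of two and $d\approx\log k$. The user wants $f(x)$. If $f$ is a polynomial of degree $D$, then $D+1$ servers suffice: the user queries points of a random line through $x$. Our aim is to lower the degree to $O(\log d)$ while spending few servers and about $d$ bits on each.

We start from an idea of \cite{BPP26}. Write $x=u+\alpha$ with $\alpha$ random. Send one server the point $u$ together with \emph{masked products} $\beta+\Gamma(u,\alpha)$, where $\Gamma$ is bilinear and $\beta$ is a random pad. From these the server can compute a value that differs from $f(x)$ by a polynomial of lower degree in $u$, whose coefficients depend on $\alpha$ and $\beta$. In \cite{BPP26} the same server carries out all the stages. The pads must then be masked in turn, and the size is multiplied by $d^{O(1)}$ at each stage. With more servers, we can simply reveal $\alpha$ and $\beta$ to all the remaining ones and continue with the new polynomial and the point $u$. The difficulty is now the size of $\Gamma$. Sending all the products $u_i\alpha_j$ costs $d^2$.

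Our first step shows that far fewer products suffice when the polynomial is \emph{dense}, meaning that its degree is somewhat larger than its number of variables. Encode $\alpha$ with a good error-correcting code, encode $u$ with a Reed--Solomon code, and multiply the two codewords coordinate by coordinate. The server forms a formal sum over all guesses for the encoding of $\alpha$, and it decodes each guess. Every wrong symbol in a guess lowers the degree of the corresponding term. A guess that decodes incorrectly has many wrong symbols, so all the error terms have degree smaller by a constant factor. This is Lemma~\ref{lem:degree}. It stops working once the degree is comparable to the number of variables.

The second step makes the polynomial dense again. Pack each group of $s$ variables into one variable over an extension field $K$. Any function of the $m$ new variables is a polynomial of degree at most $m|K|$, and the first step lowers this degree to nearly $m$. Now pass a curve defined over a much smaller field $F$ through the point of evaluation. By interpolation, the value we want is a linear combination of values at the $F$-points of the curve. Each such point has fewer bits than the original one. We call the evaluation at one of these points an \emph{instance}. We may treat each instance as an arbitrary function, and repeat. After $\log_sd$ rounds, each taking $O(\log d)$ servers, every instance is a function of $O(\log d)$ linear forms in $x$.

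The obstacle is that there are many instances, and each needs its own masked products. We overcome it by choosing the curves so that, in every round, the instances are the values of a single vector of polynomials $x^{(j)}(\mu)$ at the points $\mu$ of a finite field. These polynomials are built by iterating an $\F_b$-linear map, and so they have two kinds of low degree at once. Their univariate degree is small enough for interpolation. Their degree in the $\F_b$-coordinates of $\mu$ is also small. The second property implies that every product we need is a low-degree function of those coordinates. So we can mask and send the products for all instances together, and with suitable $s$ and $b$ this takes only $d^{1+\eps}$ symbols.

Several ingredients have been used elsewhere. Besides the masked products of \cite{BPP26}, we use evaluation over an extension field by interpolation along curves over a subfield, as in algorithms for multipoint evaluation \cite{KU11,BGKM22}. Treating many instances as values of one polynomial is the idea of packed secret sharing \cite{FY92}. Our polynomials $x^{(j)}$ are expansions in the iterates of a linearized polynomial, as in additive Fourier transforms \cite{Can89,GM10}. The reason their products span a small space is similar to the reason that generalized arithmetic progressions have small sums of dilates \cite{KL06}.

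\section{Smooth schemes}\label{sec:prelim}

Logarithms are to base $2$. Throughout, $\Fbar$ is the algebraic closure of $\F_2$, all finite fields are subfields of $\Fbar$, and $X=\F_b^d$ with $b$ a power of two. A \emph{class} is an $\Fbar$-linear space of functions $X\to\Fbar$. It is convenient to allow answers in $\Fbar$ and to convert them to bits at the very end.

\begin{definition}\label{def:scheme}
A $(q,\ell)$-scheme for a class $\cF$ consists of:
\begin{itemize}
\item sets $\Omega_1,\dots,\Omega_q$ whose sizes are powers of two and at most $2^\ell$;
\item for each $f\in\cF$, functions $A_{i,f}:\Omega_i\to\Fbar$ that depend linearly on $f$;
\item for each $x\in X$, a distribution of queries $(\omega_1,\dots,\omega_q)\in\Omega_1\times\dots\times\Omega_q$.
\end{itemize}
For every $x$ we require the following.
\begin{enumerate}
\item Each $\omega_i$ is uniformly distributed on $\Omega_i$.
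\item With probability $1$, $f(x)=\sum_{i=1}^qA_{i,f}(\omega_i)$ for all $f\in\cF$.
\end{enumerate}
\end{definition}

A scheme for $\cF$ is also a scheme for each subclass of $\cF$. A scheme for all functions gives PIR.

\begin{lemma}\label{lem:pir}
Suppose that $|X|\ge k$ and that the class of all functions on $X$ has a $(q,\ell)$-scheme. Then there is a $q$-server PIR scheme for $k$ bits with uniformly distributed queries of at most $\ell$ bits. Each answer is one bit, which is $\F_2$-linear in the database, and the sum of the answers is always the desired bit.
\end{lemma}
\begin{proof}
Identify $[k]$ with a subset of $X$, and a database with a function $f:X\to\F_2$ that vanishes outside this subset. Fix an $\F_2$-linear map $\pi:\Fbar\to\F_2$ with $\pi(1)=1$. Server $i$ answers $\pi(A_{i,f}(\omega_i))$. The answers add up to $\pi(f(x))=f(x)$.
\end{proof}

Our base case is the classical scheme for polynomials \cite{BF90}.

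\begin{lemma}\label{lem:rm}
The class of functions on $X$ given by polynomials over $\Fbar$ of degree at most $D$ has a $\bigl(D+1,\ d\log(b(D+1))\bigr)$-scheme.
\end{lemma}
\begin{proof}
Choose a polynomial of degree at most $D$ for each $f$ in the class, linearly in $f$, and call it $f$ too. Let $F$ be the smallest field containing $\F_b$ with more than $D+1$ elements, so that $|F|\le b(D+1)$. Fix distinct nonzero $\gamma_1,\dots,\gamma_{D+1}\in F$. The queries are $\omega_i=x+\gamma_i\rho$ for a uniformly random $\rho\in F^d$, and each of them is uniform on $F^d$. By Lagrange interpolation, $f(x)=\sum_ic_if(\omega_i)$ for constants $c_i$ that depend only on $\gamma_1,\dots,\gamma_{D+1}$. Take $A_{i,f}=c_if$.
\end{proof}

Next we formalize the work done by one additional server.

\begin{definition}\label{def:reduction}
A class $\cF$ \emph{reduces to} a class $\cG$ \emph{at cost} $w$ if there are an $\F_b$-vector space $W$ of dimension at most $w$ and a map $\Gamma:X\times X\to W$ with the following property. For every $f\in\cF$ there is a function $A:X\times W\to\Fbar$ such that, for all $\alpha\in X$ and $\beta\in W$, the function
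\[
f_{\alpha,\beta}(u)=f(u+\alpha)-A\bigl(u,\ \beta+\Gamma(u,\alpha)\bigr)
\]
belongs to $\cG$.
\end{definition}

Once $\Gamma$ is fixed, it is enough to find $A$ for each $f$ in a spanning set of $\cF$. By choosing $A$ on a basis and extending linearly, we may assume that $A=A_f$ is linear in $f$. Then $f_{\alpha,\beta}$ is linear in $f$ as well.

\begin{lemma}\label{lem:compose}
If $\cF$ reduces to $\cG$ at cost $w$ and $\cG$ has a $(q,\ell)$-scheme, then $\cF$ has a $\bigl(q+1,\ \ell+(d+w)\log b\bigr)$-scheme.
\end{lemma}
\begin{proof}
Given $x$, pick $(\alpha,\beta)\in X\times W$ uniformly at random and put
\[
u=x-\alpha,\qquad v=\beta+\Gamma(u,\alpha).
\]
Then sample the queries $\omega_1,\dots,\omega_q$ of the scheme for $\cG$ at the point $u$. A new server receives $(u,v)$ and answers $A_f(u,v)$. For $i\in[q]$, server $i$ receives $(\alpha,\beta,\omega_i)$ and answers $A_{i,f_{\alpha,\beta}}(\omega_i)$.

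The answers are linear in $f$, and their sum is $A_f(u,v)+f_{\alpha,\beta}(u)=f(x)$. For fixed $x$, the map $(\alpha,\beta)\mapsto(u,v)$ is a bijection of $X\times W$, so $(u,v)$ is uniform. Conditioned on any value of $(\alpha,\beta)$, the query $\omega_i$ is uniform. So $(\alpha,\beta,\omega_i)$ is uniform too.
\end{proof}

\section{Proof of upper bound}\label{sec:upper}

\subsection{An algebraic lemma}

The following lemma lowers the degree of a dense polynomial using only $R$ masked products. In the application, $Z$ is the part of the input that the server knows and $y$ is the part that it does not know.

\begin{lemma}[Degree Reduction Lemma]\label{lem:degree}
Let $Y$ be a nonempty finite set, and let $E=(E_1,\dots,E_R):Y\to\F_b^R$ map distinct elements to words at Hamming distance at least $R/2$. Let $Z=(Z_1,\dots,Z_m)$ be variables, where $1\le m\le R/4$. Let $\lambda_1,\dots,\lambda_R\in\Fbar[Z]$ be linear forms, any $m$ of which are linearly independent.

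Let $S\ge2bR$, and for each $y\in Y$ let $G_y\in\Fbar[Z]$ have degree at most $S$. Then there is a polynomial $A\in\Fbar[Z,V_1,\dots,V_R]$ such that for all $y\in Y$ and $\beta\in\Fbar^R$, the polynomial
\[
G_y(Z)-A\bigl(Z,\ \beta_1+E_1(y)\lambda_1(Z),\ \dots,\ \beta_R+E_R(y)\lambda_R(Z)\bigr)
\]
has degree at most $\left(1-\frac1{32b}\right)S$ in $Z$.
\end{lemma}
\begin{proof}
Let $\tau$ be the largest power of two with $\tau\le S/(2bR)$, and put $\sigma=(b-1)\tau$. Then
\[
\tau\ge1,\qquad \tau>\frac{S}{4bR},\qquad R\sigma\le\frac S2 .
\]
By linearity we may assume that $G_y=P(y)\,g(Z)$, where $P:Y\to\Fbar$ is arbitrary and $g$ is a monomial of degree at most $S$. If $\deg g\le S/2$, take $A=0$. So assume that $\deg g>R\sigma$.

\medskip\noindent\textbf{Step 1: Spreading the degree over many forms.}
We claim that $g$ is a sum of terms of the form
\begin{equation}\label{eq:term}
H(Z)\prod_{i\in I}\lambda_i^\sigma,
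\end{equation}
where $I\subseteq[R]$ has size $R-m$ and $H$ is homogeneous of degree $\deg g-|I|\sigma$.

Start with $I=\emptyset$ and $H=g$. Suppose that a term \eqref{eq:term} has $|I|<R-m$. Then $\deg H>m\sigma$. Choose $m$ of the forms $\lambda_i$ with $i\notin I$. They are a basis of the linear forms, so $H$ is a homogeneous polynomial in them. Each monomial of this polynomial is divisible by $\lambda_i^\sigma$ for one of the chosen indices $i$. So the term is a sum of terms with $|I|$ larger by one, and the claim follows by induction. By linearity again, we may assume that $g$ is a single term \eqref{eq:term} with $|I|=R-m$.

\medskip\noindent\textbf{Step 2: Guessing one symbol.}
For $a\in\F_b$ define
\[
\varphi_a(U,V)=\bigl(U^{b-1}-(V-aU)^{b-1}\bigr)^\tau .
\]
These polynomials have two properties.
\begin{enumerate}
\item[(i)] $\sum_{a\in\F_b}\varphi_a(U,V)=U^\sigma$.
\item[(ii)] For $a'\in\F_b$ and $\beta\in\Fbar$, the polynomial $\varphi_a(U,\beta+a'U)$ has degree at most $\sigma$ in $U$. If $a\ne a'$, its degree is at most $\sigma-\tau$.
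\end{enumerate}
For (i), recall that $\sum_{a\in\F_b}a^p$ is $0$ for $0\le p<b-1$ and is $-1$ for $p=b-1$. Expanding gives
\[
\sum_{a\in\F_b}\bigl(U^{b-1}-(V-aU)^{b-1}\bigr)=U^{b-1}.
\]
Raising to the power $\tau$ is additive in characteristic two, which gives (i). For (ii), the polynomial $U^{b-1}-(\beta+(a'-a)U)^{b-1}$ has degree at most $b-1$. Its coefficient of $U^{b-1}$ is $1-(a'-a)^{b-1}$, which vanishes when $a\ne a'$.

\medskip\noindent\textbf{Step 3: Decoding the guess.}
For $a\in\F_b^I$, let $y(a)$ be an element of $Y$ for which $E(y(a))|_I$ is closest to $a$ in Hamming distance. Define
\[
A(Z,V)=H(Z)\sum_{a\in\F_b^I}P(y(a))\prod_{i\in I}\varphi_{a_i}(\lambda_i,V_i).
\]
By (i) we have $\prod_{i\in I}\lambda_i^\sigma=\sum_a\prod_{i\in I}\varphi_{a_i}(\lambda_i,V_i)$. So after substituting $V_i=\beta_i+E_i(y)\lambda_i$, we get
\begin{equation}\label{eq:error}
G_y-A=H\sum_{a\in\F_b^I}\bigl(P(y)-P(y(a))\bigr)\prod_{i\in I}\varphi_{a_i}\bigl(\lambda_i,\ \beta_i+E_i(y)\lambda_i\bigr).
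\end{equation}
Only guesses $a$ with $y(a)\ne y$ contribute. For such an $a$, the words $E(y)|_I$ and $E(y(a))|_I$ are at distance at least $R/2-m\ge R/4$, and $a$ is at least as close to the second word as to the first. Hence $a_i\ne E_i(y)$ for at least $R/8$ indices $i\in I$. By (ii), the term of $a$ in \eqref{eq:error} has degree at most
\[
\deg g-\frac{\tau R}{8}\le S-\frac{S}{32b}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We prove the following precise form of the theorem. The implied constants in it are absolute.

\begin{theorem}\label{thm:formal}
For all integers $h\ge3$ and $k\ge16$, there is a space $X$ with $|X|\ge k$ such that the class of all functions on $X$ has a $(q,\ell)$-scheme with
\[
q\le2^{O(h^2)}(\log\log k)^2,\qquad \ell\le2^{O(h^2)}(\log\log k)^4(\log k)^{1+7/h}.
\]
\end{theorem}

To deduce Theorem~\ref{thm:main}, take $h=\max(3,\lceil14/\eps\rceil)$. Then $q=O((\log\log k)^2)$ and $q(\ell+\log q+1)=O((\log k)^{1+\eps})$. Part (1) follows from Lemma~\ref{lem:pir}. Parts (2) and (3) follow from Lemma~\ref{lem:ldc} in Appendix~\ref{app:ldc}. The other choices of $h$ in Section~\ref{sec:intro} are handled in the same way.

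\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Put
\[
s=2^h,\qquad b=2^{h^2},\qquad J=\left\lceil\frac{\log\log k}{h}\right\rceil,\qquad d=s^J,\qquad X=\F_b^d .
\]
Then $\log k\le d\le s\log k$ and $1\le J\le\log\log k$. In particular $|X|\ge k$. For $0\le j\le J$, let $m_j=s^{J-j}$.

\medskip\noindent\textbf{The curves.}
Fix a generator $c$ of the multiplicative group of $\F_b$, and let
\[
L(T)=T^b-cT .
\]
This polynomial defines an $\F_b$-linear map on every field containing $\F_b$. Let $L_i$ be its $i$-fold iterate, with $L_0(T)=T$.

To each $x\in X$ we associate vectors of polynomials $x^{(j)}(T)\in\F_b[T]^{m_j}$ for $0\le j\le J$. Let $x^{(0)}=x$, a vector of constants. For $j<J$, split $x^{(j)}$ into $s$ consecutive blocks $x^{(j)}_0,\dots,x^{(j)}_{s-1}$ of length $m_{j+1}$, and define
\begin{equation}\label{eq:curve}
x^{(j+1)}(T)=\sum_{a=0}^{s-1}T^a\,x^{(j)}_a\bigl(L(T)\bigr).
\end{equation}
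The map $x\mapsto x^{(j)}$ is $\F_b$-linear. By induction, each entry of $x^{(j)}$ is an $\F_b$-linear combination of the polynomials
\begin{equation}\label{eq:basis}
\prod_{i=0}^{j-1}L_i(T)^{a_i},\qquad 0\le a_i<s .
\end{equation}
Since $\deg L_i=b^i$ and $s\le b$, each entry has degree less than $b^j$.

\medskip\noindent\textbf{The fields.}
Let $t=\lceil2J/h\rceil+2$. Since $d=b^{J/h}$, we have $b^t\ge b^2d^2$. For $0\le j\le J$, choose $r_j\in\{j+t,\ j+t+1\}$ so that $c^{r_j}$ has multiplicative order at least $s$. This is possible for the following reason. The order of $c^r$ is $(b-1)/\gcd(r,b-1)$. For two consecutive values of $r$ these gcds are coprime divisors of $b-1$, so one of them is at most $\sqrt{b-1}$. For that value of $r$, the order is at least $\sqrt{b-1}\ge s$.

Let $F_j$ be the field with $b^{r_j}$ elements, and let $R_j=4r_jm_j$. We have $r_j\le2J+3\le5J$, and so $R_j\le20Jd\le bd^2/2$. It follows that, for $j<J$,
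\begin{equation}\label{eq:sizes}
|F_j|\ge R_j\qquad\text{and}\qquad |F_{j+1}|\ge b^{j+3}d^2\ge2bR_j\cdot b^{j+1}.
\end{equation}

\begin{claim}\label{claim:theta}
For each $j<J$ there is an extension $K_j$ of $F_j$, of degree at most $b-1$, with the following property. For every $\mu\in F_j$ there is a $\theta_\mu\in K_j$ such that $L(\theta_\mu)=\mu$ and $1,\theta_\mu,\dots,\theta_\mu^{s-1}$ are linearly independent over $F_j$.
\end{claim}
\begin{proof}
Let $\kappa\in\Fbar$ satisfy $\kappa^{b-1}=c$. Then $\kappa\ne0$ and $\kappa^b=c\kappa$. So the roots of $L$ are exactly the $b$ elements of $\F_b\kappa$. Also $\kappa^{|F_j|}=c^{r_j}\kappa$, so the conjugates of $\kappa$ over $F_j$ are its multiples by the powers of $c^{r_j}$. Hence the degree of $K_j=F_j(\kappa)$ over $F_j$ is the order of $c^{r_j}$, which lies between $s$ and $b-1$.

In particular $\kappa\notin F_j$, so $L$ has no nonzero root in $F_j$. Being additive, $L$ therefore permutes $F_j$. Given $\mu$, take $\eta\in F_j$ with $L(\eta)=\mu$ and put $\theta_\mu=\eta+\kappa$. Then $L(\theta_\mu)=\mu$. Since $\theta_\mu$ generates $K_j$ over $F_j$, it has degree at least $s$.
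\end{proof}

\noindent\textbf{The classes.}
For $0\le j\le J$, let $\cF_j$ be the span of the functions
\[
x\mapsto g\bigl(x^{(j)}(\mu)\bigr),\qquad \mu\in F_j,\quad g:F_j^{m_j}\to\Fbar\ \text{arbitrary}.
\]
For $0\le j<J$ and $S\ge0$, let $\cG_{j,S}$ be the span of the functions
\[
x\mapsto g\bigl(x^{(j+1)}(\theta_\mu)\bigr),\qquad \mu\in F_j,\quad g\in\Fbar[Z_1,\dots,Z_{m_{j+1}}],\quad \deg g\le S .
\]
Note that $\cF_0$ is the class of all functions on $X$. By \eqref{eq:curve} and $L(\theta_\mu)=\mu$,
\begin{equation}\label{eq:pack}
x^{(j+1)}(\theta_\mu)=\sum_{a=0}^{s-1}\theta_\mu^a\,x^{(j)}_a(\mu).
\end{equation}

\begin{claim}\label{claim:inclusions}
Let $j<J$.
\begin{enumerate}
\item $\cF_j\subseteq\cG_{j,S}$ for $S=m_{j+1}|K_j|$.
\item $\cG_{j,S}\subseteq\cF_{j+1}$ for every $S\le2bR_j$.
\end{enumerate}
\end{claim}
\begin{proof}
(1) The vectors $x_a^{(j)}(\mu)$ have entries in $F_j$. So by \eqref{eq:pack} and Claim~\ref{claim:theta}, the vector $x^{(j+1)}(\theta_\mu)\in K_j^{m_{j+1}}$ determines $x^{(j)}(\mu)$. Hence any function of $x^{(j)}(\mu)$ is a function of $x^{(j+1)}(\theta_\mu)$. Every function $K_j^{m_{j+1}}\to\Fbar$ is given by a polynomial of degree less than $|K_j|$ in each variable.

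(2) Let $\deg g\le2bR_j$. For each $x$, the univariate polynomial $g(x^{(j+1)}(T))$ has degree less than $2bR_jb^{j+1}$, which is at most $|F_{j+1}|$ by \eqref{eq:sizes}. Lagrange interpolation on the points of $F_{j+1}$ gives
\[
g\bigl(x^{(j+1)}(\theta_\mu)\bigr)=\sum_{\nu\in F_{j+1}}\Lambda_\nu(\theta_\mu)\,g\bigl(x^{(j+1)}(\nu)\bigr),
\]
where the Lagrange polynomials $\Lambda_\nu$ do not depend on $x$. Each summand belongs to $\cF_{j+1}$.
\end{proof}

It remains to pass from large $S$ to small $S$. The next claim does this at nearly linear cost. We prove it in Section~\ref{sec:batch}.

\begin{claim}\label{claim:batch}
Let $j<J$ and $S\ge2bR_j$, and put $S'=\left(1-\frac1{32b}\right)S$. Then $\cG_{j,S}$ reduces to $\cG_{j,S'}$ at cost
\[
w=100\,s^9J^2\,d^{1+7/h}.
\]
\end{claim}

Fix $j<J$ and start with $S_0=m_{j+1}|K_j|\le d\cdot b^{5Jb}$. Apply Claim~\ref{claim:batch} repeatedly, for as long as the degree bound is at least $2bR_j$. This stops after at most $\lceil32b\ln S_0\rceil=O(b^2h^2J)$ steps. By Claim~\ref{claim:inclusions}, these steps lead from a class containing $\cF_j$ to a class contained in $\cF_{j+1}$. Doing this for $j=0,\dots,J-1$, we get from $\cF_0$ to $\cF_J$ with $O(b^2h^2J^2)$ reductions, each of cost $w$.

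Finally, $m_J=1$. So $\cF_J$ is spanned by functions of a single element $x^{(J)}(\mu)\in F_J$. The $r_J$ coordinates of this element over $\F_b$ are linear forms in $x$. Every function on $\F_b^{r_J}$ is a polynomial of degree at most $(b-1)r_J$, so every member of $\cF_J$ is a polynomial in $x$ of degree at most $D=5bJ$. Lemma~\ref{lem:rm} gives a scheme for $\cF_J$. Applying Lemma~\ref{lem:compose} once for each reduction, we obtain a scheme for $\cF_0$ with
\[
q=O(b^2h^2J^2),\qquad
\ell\le d\log\bigl(b(D+1)\bigr)+q(d+w)\log b\le2^{O(h^2)}J^4d^{1+7/h}.
\]
Since $J\le\log\log k$ and $d^{1+7/h}\le2^{h+7}(\log k)^{1+7/h}$, the theorem follows.
\end{proof}

\subsection{Proof of Claim~\ref{claim:batch}}\label{sec:batch}

Fix $j<J$, and write $F=F_j$, $r=r_j$, $R=R_j$ and $m=m_{j+1}$. We will apply Lemma~\ref{lem:degree} once for each $\mu\in F$. The point is that one short message provides the masked products for all $\mu$.

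\medskip\noindent\textbf{The two codes.}
Let $Y=F^{m_j}$. It has dimension $rm_j=R/4$ over $\F_b$. There is an $\F_b$-linear map $E:Y\to\F_b^R$ under which every nonzero vector has weight at least $R/2$. Indeed, for a uniformly random linear map, a fixed nonzero vector has weight less than $R/2$ with probability at most $2^Rb^{-R/2}\le b^{-R/4}$. There are fewer than $b^{R/4}$ nonzero vectors, so a union bound applies.

By \eqref{eq:sizes} there are distinct $\xi_1,\dots,\xi_R\in F$. Put
\[
\lambda_i(Z)=\sum_{p=1}^m\xi_i^{\,p-1}Z_p .
\]
Any $m$ of these forms are linearly independent, by Vandermonde's determinant. Also $m\le R/4$. So $E$ and $\lambda_1,\dots,\lambda_R$ satisfy the hypotheses of Lemma~\ref{lem:degree}.

\medskip\noindent\textbf{The masked products.}
Fix a basis of $F$ over $\F_b$. Say that a function $F\to F$ has \emph{coordinate degree} at most $\Delta$ if each of its $r$ output coordinates is a polynomial over $\F_b$, of total degree at most $\Delta$, in the $r$ input coordinates. An $\F_b$-linear map has coordinate degree at most $1$. Multiplication in $F$ is $\F_b$-bilinear, so the coordinate degree of a product is at most the sum of those of its factors.

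Each $L_i$ is $\F_b$-linear on $F$. So by \eqref{eq:basis}, for every $x\in X$, each entry of $\mu\mapsto x^{(j)}(\mu)$ has coordinate degree at most $js$. The same then holds for every $\F_b$-linear function of the vector $x^{(j)}(\mu)$ with values in $F$.

Let $W$ be the space of arrays $(v_{i,a})$, indexed by $i\in[R]$ and $0\le a<s$, of functions $F\to F$ of coordinate degree at most $2js$. For $u,\alpha\in X$ define
\begin{equation}\label{eq:gamma}
\Gamma(u,\alpha)_{i,a}(\mu)=E_i\bigl(\alpha^{(j)}(\mu)\bigr)\cdot\lambda_i\bigl(u^{(j)}_a(\mu)\bigr).
\end{equation}
Both factors have coordinate degree at most $js$ as functions of $\mu$. Hence $\Gamma(u,\alpha)\in W$.

\medskip\noindent\textbf{The cost.}
Since $j\le r$, the number of monomials of degree at most $2js$ in $r$ variables is
\[
\binom{r+2js}{r}\le\left(\frac{e(r+2js)}{r}\right)^r\le\bigl(e(1+2s)\bigr)^r\le(7s)^r .
\]
We have $r\le5J$, $r\le j+2J/h+4$ and $m_js^j=d$. Therefore
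\[
\dim_{\F_b}W\le Rsr(7s)^r=4sr^2m_j(7s)^r\le100\,sJ^2\cdot d\cdot7^J\cdot(7s)^{2J/h+4}.
\]
Now $7^J\le8^J=d^{3/h}$. Also $7s\le s^2$, so $(7s)^{2J/h+4}\le s^8d^{4/h}$. This gives $\dim_{\F_b}W\le w$.

\medskip\noindent\textbf{The reduction.}
It is enough to treat a spanning function
\[
f(x)=g\bigl(x^{(j+1)}(\theta)\bigr),\qquad \theta=\theta_\mu,\quad \mu\in F,\quad \deg g\le S.
\]
Split $y\in Y$ into blocks $y_0,\dots,y_{s-1}\in F^m$, and put
\[
G_y(Z)=g\Bigl(Z+\sum_{a=0}^{s-1}\theta^ay_a\Bigr).
\]
Each $G_y$ has degree at most $S$, and $S\ge2bR$. Let $A_0(Z,V)$ be the polynomial that Lemma~\ref{lem:degree} provides for this family. For $u\in X$ and $v\in W$, define
\[
A(u,v)=A_0\Bigl(u^{(j+1)}(\theta),\ \sum_a\theta^av_{1,a}(\mu),\ \dots,\ \sum_a\theta^av_{R,a}(\mu)\Bigr).
\]

Now fix $\alpha\in X$ and $\beta\in W$. Put $y=\alpha^{(j)}(\mu)\in Y$ and $\beta'_i=\sum_a\theta^a\beta_{i,a}(\mu)$. These quantities do not depend on $u$. For $u\in X$, write $z=u^{(j+1)}(\theta)$ and $v=\beta+\Gamma(u,\alpha)$. By the linearity of $x\mapsto x^{(j+1)}$ and \eqref{eq:pack},
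\[
f(u+\alpha)=G_y(z).
\]
By \eqref{eq:gamma} and \eqref{eq:pack},
\[
\sum_a\theta^av_{i,a}(\mu)=\beta_i'+E_i(y)\,\lambda_i\Bigl(\sum_a\theta^au_a^{(j)}(\mu)\Bigr)=\beta'_i+E_i(y)\,\lambda_i(z).
\]
Consequently,
\[
f(u+\alpha)-A(u,v)=G_y(z)-A_0\bigl(z,\ \beta'_1+E_1(y)\lambda_1(z),\ \dots,\ \beta'_R+E_R(y)\lambda_R(z)\bigr).
\]
By Lemma~\ref{lem:degree}, the right side is a polynomial of degree at most $S'$ in $z=u^{(j+1)}(\theta_\mu)$, with coefficients that do not depend on $u$. As a function of $u$, it therefore belongs to $\cG_{j,S'}$. This proves Claim~\ref{claim:batch}.\qed

\appendix

\section{LDCs from smooth schemes}\label{app:ldc}

This appendix converts a scheme into a code. Tabulating the answers, as in \cite{KT00}, tolerates only about a $1/q$ fraction of errors. Since our $q$ grows with $k$, we also show how to reach a constant fraction. For that we use the familiar sampling property of XOR codes (see, e.g., \cite{IJKW10}).

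\begin{definition}
A map $\cC:\bits^k\to\bits^n$ is a \emph{$q$-query LDC with error $\eta$ at radius $\delta$} if there is a randomized algorithm with the following property. Given $i\in[k]$ and oracle access to a word that differs from $\cC(y)$ in at most $\delta n$ positions, it makes at most $q$ queries and outputs $y_i$ with probability at least $1-\eta$.
\end{definition}

\begin{lemma}\label{lem:ldc}
Suppose that $|X|\ge k$ and that the class of all functions on $X$ has a $(q,\ell)$-scheme, where $q\ge2$ and $\ell$ is an integer. Then there are binary linear codes for messages of $k$ bits with the following parameters.
\begin{enumerate}
\item Length $q2^\ell$, $q$ queries, and error $q\delta$ at every radius $\delta$.
\item Length $(2q2^\ell)^{36q}$, $O(q\log q)$ queries, and error $1/3$ at radius $1/20$.
\end{enumerate}
Both decoders are non-adaptive and never err on an uncorrupted codeword.
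\end{lemma}
\begin{proof}
(1) Take the PIR scheme of Lemma~\ref{lem:pir}. Pad the queries with random bits that the servers ignore, so that each query is uniform on $\bits^\ell$. The codeword lists every server's answer to every query, and has length $n=q2^\ell$. The decoder reads the $q$ answers and adds them. Each position is read with probability $q/n$. So a set of $\delta n$ corrupted positions is hit with probability at most $q\delta$.

(2) Let $z\in\bits^{2n}$ be the codeword of part (1) followed by $n$ zeros, and let $t=36q$. The new codeword has one entry $z_{p_1}+\dots+z_{p_t}\in\F_2$ for each $p\in[2n]^t$.

Let $\chi:[2n]^t\to\bits$ be the indicator of the corrupted entries, and let $\delta\le1/20$ be its mean. For $a\in[2n]$ put
\[
\chi_i(a)=\E[\chi(p)\mid p_i=a],\qquad \bar\chi(a)=\frac1t\sum_{i=1}^t\chi_i(a).
\]
The function $\chi_i(p_i)-\delta$ is the orthogonal projection of $\chi$ onto the mean-zero functions of $p_i$. These $t$ subspaces are mutually orthogonal. By convexity and Bessel's inequality,
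\[
\E_a\bigl(\bar\chi(a)-\delta\bigr)^2\le\frac1t\sum_{i=1}^t\E_a\bigl(\chi_i(a)-\delta\bigr)^2\le\frac{\E[\chi^2]}{t}\le\frac1{20t}.
\]
Call $a$ \emph{bad} if $\bar\chi(a)>1/5$. By Markov's inequality, the fraction of bad elements of $[2n]$ is at most $\frac1{20t}\left(\frac{20}3\right)^2<\frac3t$. So at most $n/(6q)$ elements are bad.

To read $z_a$, pick $i\in[t]$ uniformly, and pick $p$ uniformly subject to $p_i=a$. Obtain $p'$ from $p$ by replacing $p_i$ with a uniformly random element of $\{n+1,\dots,2n\}$. Output the sum of the entries at $p$ and $p'$. This equals $z_a$ if neither entry is corrupted. The entry at $p$ is corrupted with probability $\bar\chi(a)$. For each $i$, the point $p'$ is uniform on half of $[2n]^t$, so its entry is corrupted with probability at most $2\delta\le1/10$. If $a$ is not bad, one trial is therefore correct with probability at least $7/10$. The majority of $O(\log q)$ independent trials is then wrong with probability at most $1/(6q)$.

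The new decoder runs the decoder of part (1) and reads each of its $q$ positions in this way. It asks for a bad position with probability at most $\frac{n}{6q}\cdot\frac qn=\frac16$. If it asks for none, it misreads some position with probability at most $1/6$. The total error is at most $1/3$.
\end{proof}

\end{document}
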